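\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[top=30mm,right=30mm,bottom=30mm,left=30mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FG}{\mathcal{F}}
\newcommand{\PC}{\mathcal{P}}
\newcommand{\SC}{\mathcal{S}}
\newcommand{\TC}{\mathcal{T}}
\newcommand{\CB}{\mathbf{C}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\varep}{\varepsilon}

\begin{document}

\title{Word Values in Special Linear Groups}
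\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be a word which is not a proper power. We prove that, over any field, every element of $\SL_n$ whose eigenspaces have dimension at most $\varep n$ is a value of $w$, where $\varep>0$ depends only on $w$. For $G=\PSL_n(q)$ of large rank, this establishes the surjectivity conjecture for word maps at every element whose centralizer has order at most $|G|^\delta$, and hence at all but $|G|^{1-\delta}$ elements.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $w$ be a non-trivial element of the free group $\FG$ on $x_1,\ldots,x_m$, and let $w(G)$ denote the set of values of $w$ on a group $G$. By a theorem of Borel \cite{Bo}, $w(G)$ is Zariski dense when $G$ is a semisimple algebraic group. For finite simple groups, the strongest general results concern products of word values. One has $w(G)^2=G$ once $|G|$ is large \cite{LST1}, and the product of two independent word values is almost uniformly distributed \cite{LST2}. Such problems reduce, by the Frobenius formula, to estimates for character values. They were among the motivations for the bounds of Guralnick, Larsen, and Tiep \cite{GLT} at elements $g$ with $|\CB_G(g)|\leq |G|^\delta$, which were followed by bounds at all elements in \cite{LT}.

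Much less is known about $w(G)$ itself, for which there is no comparable formula. Proper powers are not surjective in general. Other words can fail to be surjective on $\PSL_2(q)$ for infinitely many $q$ \cite{JLO}, and the image can be almost arbitrary if the word is allowed to depend on the group \cite{Lu}. It is conjectured, however, that a fixed word which is not a proper power is surjective on all finite simple groups of sufficiently large rank; see the surveys \cite{Sh,BGK}. This is known for special words, such as the commutator \cite{LOST}.

For an arbitrary word, Larsen and Shalev \cite{LS} showed that $w(G)$ has density at least $c/r$ in large groups of Lie type of rank $r$, linear and unitary groups excepted. For $\SL_n(q)$, Nikolov and Pyber \cite{NP} gave a lower bound which decays exponentially in $n$. Schneider and Thom \cite{ST} showed that, in large rank, every element is close to a word value in the rank metric. To our knowledge, it was not known for a general non-power $w$ that the density of its image in $\SL_n(q)$ is bounded away from $0$ as $n\to\infty$, or that the image in $\SL_n(\mathbb C)$ contains all regular semisimple elements when $n$ is large.

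In this paper we prove the conjecture for linear groups in the range of elements considered in \cite{GLT}. The proof does not use characters, and it works over every field.

A solution of $w(x_1,\ldots,x_m)=g$ is a representation of $\FG$ in which $w$ acts as $g$. We start from a representation in which $w$ acts, apart from a small summand, as a permutation with long cycles, and we perturb the generators. To first order, the effect on $w$ is given by its Fox derivatives. When $w$ is not a proper power, we construct representations for which the resulting linear map is onto. They are periodic along a long circle, so that an entry of the matrix $w$ can be changed by changing only nearby entries of the generators. If the rows and the columns concerned are far apart, the terms of higher order vanish. Enough entries can be changed in this way to make $w$ cyclic and to prescribe its characteristic polynomial, except for a bounded number of coefficients at either end. These coefficients, and the small invariant factors of $g$, are supplied by an auxiliary summand, whose unwanted part is merged into the large cyclic blocks.

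The free differential calculus \cite{Fox}, and the related Magnus embedding, have been applied to word images in \cite{ET,BZ,ST}. The linear algebra of \S\ref{sec:chains} is a variant of pole assignment in control theory \cite{Wo}, and of the cross-section of regular classes by companion matrices \cite{St}.

\begin{defi}
\begin{enumerate}[\rm(i)]
\item A word $w\in\FG$ is a \emph{non-power} if it is not of the form $u^k$ with $u\in\FG$ and $k\geq 2$. In particular, $w\neq 1$.
\item For a field $\FF$ and $g\in\GL_n(\FF)$, let $e(g)$ be the largest dimension of an eigenspace of $g$ over $\overline\FF$. It equals the number of blocks in the rational canonical form of $g$. We call $g$ \emph{regular} if $e(g)=1$.
\end{enumerate}
\end{defi}

Our main result is as follows.

\begin{theorem}\label{main1}
For every non-power $w$, there exists $\varep>0$ with the following property. If $\FF$ is any field and $g\in\SL_n(\FF)$ satisfies $e(g)\leq\varep n$, then
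$$g\in w(\SL_n(\FF)).$$
In particular, if $n\geq 1/\varep$, then every regular element of $\SL_n(\FF)$ is a value of $w$.
\end{theorem}

The hypothesis on $w$ is necessary. If $n\geq2$, a regular unipotent $g\in\SL_n(p)$ is not a $p^{\mathrm{th}}$ power, since $g=h^p$ would give $g-1=(h-1)^p$ with $h-1$ nilpotent, and so $e(g)\geq2$.

For finite fields we obtain the following statement, uniformly in $q$.

\begin{theorem}\label{main2}
For every non-power $w$, there exist $\delta>0$ and $n_0$ such that the following hold for all $n\geq n_0$, all prime powers $q$, and $G=\SL_n(q)$ or $\PSL_n(q)$.
\begin{enumerate}[\rm(i)]
\item If $g\in G$ and $|\CB_G(g)|\leq|G|^\delta$, then $g\in w(G)$.
\item $|w(G)|\geq|G|-|G|^{1-\delta}$.
\end{enumerate}
\end{theorem}

Because the field in Theorem \ref{main1} is arbitrary, the theorem can be applied to the generic matrix. This gives information on the fibers of the word map. In large rank and large field size, a single word value is then almost uniform, where \cite{LST2} requires two. For $\SL_2(q)$ this question was studied in \cite{BK}.

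\begin{theorem}\label{main3}
For every non-power $w$, there exists $n_0$ such that the following hold for each $n\geq n_0$.
\begin{enumerate}[\rm(i)]
\item Over every field, the morphism $w:\SL_n^m\to\SL_n$ has a rational section, and its generic fiber is geometrically integral.
\item Let $G=\SL_n(q)$ or $\SU_n(q)$. Then
$$\sum_{g\in G}\biggl|\frac{|w^{-1}(g)|}{|G|^m}-\frac1{|G|}\biggr|=O(q^{-1/2}),$$
where the implied constant depends on $w$ and $n$.
\end{enumerate}
\end{theorem}

We also obtain an application to Waring's problem over arbitrary fields, see Corollary \ref{waring}. We do not prove the full conjecture: elements with an eigenspace of dimension greater than $\varep n$ are not covered, and, apart from Theorem \ref{main3}(ii), neither are the other classical groups.

\section{Preliminaries}

From now on $w$ is a fixed non-power, and all constants depend only on $w$. A \emph{module} is a representation of $\FG$, and elements of $\FG$ are identified with the operators by which they act. Duals, tensor products, and spaces of homomorphisms carry the usual actions. Note that $w(\SL_n(\FF))$ is stable under conjugation by $\GL_n(\FF)$.

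Replacing $w$ by a conjugate, we may assume that
$$w=x_{a_\ell}^{\sigma_\ell}\cdots x_{a_1}^{\sigma_1},\qquad \sigma_j=\pm1,$$
is cyclically reduced. Let $y_j$ be the product of the rightmost $j$ letters, so that $y_0=1$ and $y_\ell=w$. For $1\leq j\leq\ell$, set $b_j:=y_{j-1}$ if $\sigma_j=1$, and $b_j:=y_j$ if $\sigma_j=-1$.

\begin{lemma}\label{noncomm}
If $j\neq j'$ and $a_j=a_{j'}$, then $b_jwb_j^{-1}$ and $b_{j'}wb_{j'}^{-1}$ do not commute.
\end{lemma}

\begin{proof}
Write $b_j=y_i$ and $b_{j'}=y_{i'}$. Then $i\not\equiv i'\pmod\ell$, since otherwise the letters in positions $j$ and $j'$ would be mutually inverse and cyclically adjacent. So we may assume $0<i-i'<\ell$. The word $w':=y_{i'}wy_{i'}^{-1}$ is a cyclically reduced non-power of length $\ell$, and $u:=y_iy_{i'}^{-1}$ has length $i-i'$. Hence $u\notin\langle w'\rangle$. Now $\langle w'\rangle$ is a maximal cyclic subgroup of $\FG$, so it is malnormal and equal to the centralizer of $w'$. Therefore $uw'u^{-1}$ does not commute with $w'$.
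\end{proof}

For any module $E$, the \emph{Fox map} is
$$\partial:E^m\to E,\qquad \partial(z_1,\ldots,z_m):=\sum_{j=1}^\ell\sigma_j\,b_j^{-1}\cdot z_{a_j}.$$

\begin{lemma}\label{fox}
Let $E$ and $V$ be finite-dimensional modules over a field.
\begin{enumerate}[\rm(i)]
\item If the Fox map of $E$ is not surjective, then there is a nonzero $\xi\in E^*$ with
$$w\xi=\xi,\qquad\sum_{j:\,a_j=a_1}\sigma_jb_j\xi=0.$$
\item Let $z_1,\ldots,z_m\in\End(V)$ be nilpotent, and set $z^{(j)}:=b_j^{-1}z_{a_j}b_j$. Then
$$w\bigl(x_1(1+z_1),\ldots,x_m(1+z_m)\bigr)=w\cdot(1+z^{(\ell)})^{\sigma_\ell}\cdots(1+z^{(1)})^{\sigma_1}.$$
Moreover, $\sum_j\sigma_jz^{(j)}=\partial(z_1,\ldots,z_m)$ in the module $\End(V)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\xi\neq0$ annihilate the image of $\partial$. The second equation follows by varying $z_{a_1}$. Next, $\sigma_jb_j^{-1}(1-x_{a_j}^{-1})=y_{j-1}^{-1}-y_j^{-1}$ in $\ZZ\FG$. Taking $z_a=(1-x_a^{-1})v$, we see that the image of $\partial$ contains $(1-w^{-1})v$ for every $v\in E$. Hence $w\xi=\xi$.

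(ii) For either value of $\sigma_j$ we have $(x_{a_j}(1+z_{a_j}))^{\sigma_j}y_{j-1}=y_j(1+z^{(j)})^{\sigma_j}$. The formula follows by induction on $j$, and the last statement is the definition of $\partial$.
\end{proof}

A \emph{labelled set} is a finite $\FG$-set $\Omega$ together with a function $\nu:\{1,\ldots,m\}\times\Omega\to\ZZ$. We regard $(a,\omega)$ as an edge from $\omega$ to $x_a\omega$. A \emph{cycle} is an orbit $c$ of $\langle w\rangle$ on $\Omega$, and its \emph{winding number} is
\begin{equation}\label{winding}
\nu(c):=\sum_{\omega\in c}\sum_{j=1}^\ell\sigma_j\,\nu(a_j,b_j\omega).
\end{equation}
Let $C$ be an automorphism of a free module $U$ of finite rank over a commutative ring. We define a representation of $\FG$ by
$$\Omega(C):=\bigoplus_{\omega\in\Omega}\omega\otimes U,\qquad x_a(\omega\otimes u):=x_a\omega\otimes C^{\nu(a,\omega)}u.$$
When $C$ is a unit of the ring, $U$ is understood to be the ring itself. We have $\Omega(C)\oplus\Omega(C')=\Omega(C\oplus C')$ and $\Omega(C)^*=\Omega(C^\vee)$, where $C^\vee$ is the inverse transpose of $C$. If $\omega$ lies in the cycle $c$, then $w^{|c|}$ acts on $\omega\otimes U$ as $C^{\nu(c)}$. Consequently,
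\begin{equation}\label{charpoly}
\det\bigl(1-sw^{\pm1}\mid\Omega(C)\bigr)=\prod_c\det\bigl(1-s^{|c|}C^{\pm\nu(c)}\bigr).
\end{equation}

\section{Surjectivity of the Fox map}

Fix an embedding of $\FG$ in $\SL_2(\ZZ)$ under which all non-trivial elements are hyperbolic. For a prime $p\geq5$, consider the images of the elements of $\FG$ in $\PSL_2(p)$, acting on $\mathbb P^1(\FF_{p^2})$. Suppose $p$ is large. Then $w$ has exactly two fixed points, which form its \emph{axis}, and the order of $w$ exceeds any bound prescribed in advance. A non-trivial power of $w$ has the same two fixed points and no others. Elements with the same axis commute. So Lemma \ref{noncomm} implies, for large $p$, that
\begin{equation}\label{axes}
\begin{gathered}
\mbox{if $j\neq j'$ and $a_j=a_{j'}$, then $b_jwb_j^{-1}$ and $b_{j'}wb_{j'}^{-1}$ have different axes,}\\
\mbox{and the subgroups of $\PSL_2(p)$ which they generate meet trivially.}
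\end{gathered}
\end{equation}

\begin{lemma}\label{regular-set}
For every integer $d\geq2$, there is a labelled set $\Omega$ with the following properties.
\begin{enumerate}[\rm(i)]
\item All cycles have the same length.
\item If $\Sigma$ is a union of at most $d$ cycles and $c\subseteq\Sigma$ is a cycle, then there is $\omega\in c$ such that $b_1\omega\notin b_j\Sigma$ for all $j\neq1$ with $a_j=a_1$.
\item The winding numbers of the cycles are nonzero and pairwise distinct.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Omega=\PSL_2(p)$ with the action by left multiplication, where $p$ is so large that \eqref{axes} holds and the order $k$ of $w$ exceeds $d\ell$. Every cycle has length $k$. For any cycle $c'$, the set $b_jc'$ is a right coset of $\langle b_jwb_j^{-1}\rangle$. If $j\neq1$ and $a_j=a_1$, then \eqref{axes} gives $|b_1c\cap b_jc'|\leq1$. So at most $d\ell<k$ elements of $c$ fail the condition in (ii).

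Now regard $\nu(c)$ as a linear form in the values of $\nu$. Apply (ii) to $\Sigma=c\cup c'$. The variable $\nu(a_1,b_1\omega)$ occurs in $\nu(c)$ with coefficient $\sigma_1$, and it does not occur in $\nu(c')$ if $c'\neq c$. Thus these linear forms are nonzero and pairwise distinct, and any $\nu$ outside finitely many hyperplanes satisfies (iii).
\end{proof}

\begin{lemma}\label{delta}
There is a labelled set $\Delta$ with the following properties.
\begin{enumerate}[\rm(i)]
\item One cycle has length $1$ and winding number $1$. Every other cycle $c$ satisfies $|\nu(c)|<|c|$.
\item For every invertible matrix $C$ over a field, each $x_a$ has determinant $1$ on $\Delta(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be the set of $2$-element subsets of $\mathbb P^1(\FF_{p^2})$, where \eqref{axes} holds and $w$ has order greater than $4\ell$. Let $\omega_0\in\Delta$ be the axis of $w$. If $w^i\omega=\omega$ with $1\leq i\leq2\ell$, then $w^{2i}\neq1$ fixes both points of $\omega$, so $\omega=\omega_0$. Hence every cycle other than $\{\omega_0\}$ has length greater than $2\ell$.

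Since $b_j\omega_0$ is the axis of $b_jwb_j^{-1}$, the $\ell$ edges $(a_j,b_j\omega_0)$ are distinct by \eqref{axes}. Give the edge $(a_1,b_1\omega_0)$ the label $\sigma_1$. Give the label $-\sigma_1$ to one edge $(a_1,\omega)$ which is not among these $\ell$ edges, and give all other edges the label $0$. By \eqref{winding}, $\nu(\{\omega_0\})=1$, and $|\nu(c)|\leq2\ell$ for every cycle $c$. This proves (i). As $\PSL_2(p)$ is perfect, it acts on $\Delta$ by even permutations. Also $\sum_\omega\nu(a,\omega)=0$ for each $a$. This proves (ii).
\end{proof}

We fix such a set $\Delta$. The next lemma will be used to prescribe the extreme coefficients of a characteristic polynomial.

\begin{lemma}\label{jets}
Let $\FF$ be a field, $k\geq1$, and $\alpha_+,\alpha_-\in1+s\FF[[s]]$. There is $C\in\SL_{2k}(\FF)$ such that, for both signs,
$$\det\bigl(1-sw^{\pm1}\mid\Delta(C)\bigr)\equiv\alpha_\pm\pmod{s^k}.$$
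\end{lemma}

\begin{proof}
Take a companion matrix $C$ with $\det(1-sC)=\sum_{i=0}^{2k}\gamma_is^i$ and $\gamma_0=\gamma_{2k}=1$. Then $\det C=1$ and $\det(1-sC^{-1})=\sum_i\gamma_{2k-i}s^i$. For $\nu\in\ZZ$, the coefficient of $s^h$ in $\det(1-sC^\nu)$ is a symmetric function of degree $|\nu|h$ in the eigenvalues of $C$ or of $C^{-1}$. It is therefore an integer polynomial in the $\gamma_j$ and $\gamma_{2k-j}$ with $j\leq|\nu|h$.

Let $1\leq i<k$. By \eqref{charpoly} and Lemma \ref{delta}(i), the coefficient of $s^i$ in $\det(1-sw\mid\Delta(C))$ equals $\gamma_i$ plus a polynomial in the $\gamma_j$ and $\gamma_{2k-j}$ with $j<i$. The same holds for $w^{-1}$, with $\gamma_{2k-i}$ in place of $\gamma_i$. So we can solve successively for $i=1,\ldots,k-1$.
\end{proof}

Let $\Gamma$ be a labelled set given by Lemma \ref{regular-set} with $d=2$, and let $\Theta$ be one given by that lemma with
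$$d:=|\Gamma|\cdot\max(|\Gamma|,|\Delta|).$$
Choose eight distinct primes, each larger than the difference of any two winding numbers of $\Theta$. Multiply them in pairs to obtain pairwise coprime integers $\rho_1,\ldots,\rho_4$, and let $\Phi_i$ be the cyclotomic polynomial of index $\rho_i$.

\begin{propo}\label{onto}
Let $i\neq i'$, and let
$$R:=\ZZ[\pi^{\pm1},\lambda^{\pm1},\zeta,\zeta']/(\Phi_i(\zeta),\Phi_{i'}(\zeta')).$$
The Fox map of each of the following modules over $R$ has an $R$-linear right inverse:
\begin{enumerate}[\rm(a)]
\item $\Theta(\zeta)\otimes\Gamma(\pi)\otimes\Theta(\zeta')\otimes\Gamma(\lambda)$;
\item $\Theta(\zeta)\otimes\Gamma(\pi)\otimes\Delta(\lambda)$;
\item $\Theta(\zeta)\otimes\Gamma(\pi)$.
\end{enumerate}
The same is true if the variables which do not occur in the module are omitted from $R$.
\end{propo}

\begin{proof}
These modules are free of finite rank over $R$. By Nakayama's lemma, it suffices to prove that $\partial$ is surjective after any homomorphism from $R$ to an algebraically closed field. In such a field, the order of $\zeta$ is $\rho_i$ or one of its two prime factors, and similarly for $\zeta'$. So the elements $\zeta^{\nu(c)}$, where $c$ runs over the cycles of $\Theta$, are pairwise distinct, and $\langle\zeta\rangle\cap\langle\zeta'\rangle=1$.

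Write the module as $\Theta(\zeta)\otimes E$, and let $k$ be the length of the cycles of $\Theta$. We claim that at most $d$ powers of $\zeta$ are eigenvalues of $w^k$ on $E^*$. In cases (b) and (c) this holds because $\dim E\leq d$. In case (a), $w^k$ acts diagonally on $\Theta(\zeta')$ by powers of $\zeta'$. So its eigenvalues on $E^*$ lie in at most $|\Gamma|^2\leq d$ cosets of $\langle\zeta'\rangle$, and each coset contains at most one power of $\zeta$.

Suppose $\partial$ is not surjective, and let
$$\xi=\sum_{\omega\in\Theta}\omega\otimes\xi_\omega\in\Theta(\zeta^{-1})\otimes E^*$$
be as in Lemma \ref{fox}(i). As $w\xi=\xi$, the set $\Sigma:=\{\omega\mid\xi_\omega\neq0\}$ is a non-empty union of cycles. If $\omega\in c\subseteq\Sigma$, then $w^k\xi_\omega=\zeta^{\nu(c)}\xi_\omega$. By the claim, $\Sigma$ consists of at most $d$ cycles. The nonzero components of $b_j\xi$ are indexed by $b_j\Sigma$. So, for $\omega$ as in Lemma \ref{regular-set}(ii), exactly one term of $\sum_{j:\,a_j=a_1}\sigma_jb_j\xi$ has a nonzero component at $b_1\omega$. This is a contradiction, since the sum is $0$.
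\end{proof}

\section{Local perturbations}

Let $\FF$ be any field. For $1\leq i\leq4$, let $\zeta_i$ be the direct sum of an even number of copies of the companion matrix of $\Phi_i$, the numbers being chosen so that the four matrices have the same size. Let $\pi_N$ be the automorphism of $\FF[\ZZ/N\ZZ]$ induced by translation by $1$.

\begin{defi}
\begin{enumerate}[\rm(i)]
\item The \emph{tube} of type $i$ and length $N$ is the module $\Theta(\zeta_i)\otimes\Gamma(\pi_N)$ over $\FF$. As a vector space it is graded by $\ZZ/N\ZZ$, and the graded pieces are called \emph{sites}.
\item A \emph{core} is a module $\Delta(C)\oplus\FF^h$, where $C$ is any invertible matrix over $\FF$, and $\FG$ acts trivially on $\FF^h$.
\item A \emph{standard module} is a direct sum $V$ of a core $J$ and finitely many tubes.
\end{enumerate}
\end{defi}

All sites have the same dimension $D$, which depends only on $w$. Each $x_a$ has determinant $1$ on a core by Lemma \ref{delta}(ii). It also has determinant $1$ on a tube, since a tube is the sum of two copies of a module defined over $\ZZ$.

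The distance between two sites of one tube is their distance in the cyclic graph $\ZZ/N\ZZ$. Sites of different tubes are at infinite distance. For a set $\sS$ of sites of $V$, let $V[\sS]$ be their sum, and let $\sS^{(r)}$ be the set of sites within distance $r$ of $\sS$. Using the decomposition of $V$ into $J$ and the sites, we regard $\Hom(V[\sS],V[\sT])$, $\Hom(V[\sS],J)$, and $\Hom(J,V[\sT])$ as subspaces of $\End(V)$.

\begin{lemma}\label{local}
There is a constant $r$ such that the following hold for every standard module $V$, over any field, and all sites $P$ and $Q$ of $V$.
\begin{enumerate}[\rm(i)]
\item Each $y_j^{\pm1}$ maps $P$ into $V[P^{(r)}]$.
\item If $P$ and $Q$ lie in tubes of different types, then
$$\Hom(P,Q)\subseteq\partial\bigl(\Hom(V[P^{(r)}],V[Q^{(r)}])^m\bigr).$$
\item $\Hom(P,J)\subseteq\partial\bigl(\Hom(V[P^{(r)}],J)^m\bigr)$ and $\Hom(J,Q)\subseteq\partial\bigl(\Hom(J,V[Q^{(r)}])^m\bigr)$.
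\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) holds because the labels of $\Gamma$ are fixed.

For (ii), let $\TC$ and $\TC'$ be tubes of types $i\neq i'$ and lengths $N$ and $N'$. Then
$$\Hom(\TC',\TC)=\Theta(\zeta_i)\otimes\Gamma(\pi_N)\otimes\Theta(\zeta_{i'}^\vee)\otimes\Gamma(\pi_{N'}^\vee).$$
Here $\Phi_{i'}(\zeta_{i'}^\vee)=0$, and $\pi_{N'}^\vee$ is translation by $1$ on the dual basis. So this module is obtained from the one in Proposition \ref{onto}(a) by tensoring with an $R$-module on which $\zeta,\pi,\zeta',\lambda$ act through $\zeta_i,\pi_N,\zeta_{i'}^\vee,\pi_{N'}^\vee$. A fixed right inverse of $\partial$ over $R$ induces one here. Its matrix entries involve only finitely many powers of $\pi$ and $\lambda$. Hence it displaces the source site and the target site by a bounded amount, independent of $\FF$, $N$, and $N'$.

Part (iii) follows in the same way from cases (b) and (c) of Proposition \ref{onto}. Now $\lambda$ acts through $C$ or $C^\vee$ and does not displace sites, so the bound is independent of $C$ and of its size.
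\end{proof}

We fix such a constant $r$. The next proposition shows that certain perturbations of the operator $w$ are exact word values.

\begin{propo}\label{perturb}
Let $V$ be a standard module, and let $\sS$ and $\sT$ be sets of sites at distance greater than $10r$ from each other. Let $Z\in\End(V)$ be a sum of elements of spaces of the following three kinds:
\begin{enumerate}[\rm(a)]
\item $\Hom(P,Q)$, where $P\in\sS$ and $Q\in\sT$ lie in tubes of different types;
\item $\Hom(P,J)$, where $P\in\sS$ lies in a tube of type $2$;
\item $\Hom(J,Q)$, where $Q\in\sT$ lies in a tube of type $1$.
\end{enumerate}
Then $w+Z\in w(\SL(V))$.
\end{propo}

\begin{proof}
Write $w+Z=w(1+Y)$. Then $Y=w^{-1}Z$ has the same form as $Z$, with $\sT$ replaced by $\sT^{(r)}$. Write $Y=Y'+Y''$, where $Y'$ collects the terms of kinds (b) and (c).

The sets $\sS^{(5r)}$ and $\sT^{(5r)}$ are disjoint. Hence
$$\mathfrak n:=\Hom(V[\sS^{(5r)}],J)\oplus\Hom(J,V[\sT^{(5r)}])\oplus\Hom(V[\sS^{(5r)}],V[\sT^{(5r)}])$$
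is a subalgebra of $\End(V)$ with $\mathfrak n^3=0$. The product of two elements of $\mathfrak n$ is the composite of the second component of one with the first component of the other.

By Lemma \ref{local}(iii), $Y'=\partial(z')$, where each $z'_a$ is the sum of a map from the type $2$ part of $V[\sS^{(2r)}]$ to $J$ and a map from $J$ to the type $1$ part of $V[\sT^{(2r)}]$. Let $z''$ be any $m$-tuple in $\Hom(V[\sS^{(4r)}],V[\sT^{(4r)}])$, and put $z:=z'+z''$. By Lemma \ref{local}(i), all $z_a$ and all $z^{(j)}=b_j^{-1}z_{a_j}b_j$ lie in $\mathfrak n$. Therefore
$$(1+z^{(\ell)})^{\sigma_\ell}\cdots(1+z^{(1)})^{\sigma_1}=1+Y'+\partial(z'')+W,$$
where $W$ is the sum of the quadratic terms. It does not depend on $z''$, and it is a map from the type $2$ part of $V[\sS^{(3r)}]$ to the type $1$ part of $V[\sT^{(3r)}]$. By Lemma \ref{local}(ii), we can choose $z''$ so that $\partial(z'')=Y''-W$.

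Lemma \ref{fox}(ii) now shows that the value of $w$ at the elements $x_a(1+z_a)$ is $w(1+Y)$. These elements lie in $\SL(V)$, since each $z_a$ is nilpotent.
\end{proof}

We next describe the action of $w$ on a tube. Given an integer $K\geq2$, a \emph{loop} of length $L\geq4K$ is a vector space with a basis $(v_i)_{i\in\ZZ/L\ZZ}$ and the operator $v_i\mapsto v_{i+1}$. We call $v_0$ the \emph{base} vector, and we call $v_i$ \emph{remote} if $K-1\leq i\leq L-K+1$.

\begin{lemma}\label{loops}
There are constants $K\geq2$, $N_0$, and $M_0$ such that, whenever $N_0\mid N$, any tube of length $N$ is a direct sum of loops under the action of $w$, with the following properties.
\begin{enumerate}[\rm(i)]
\item The number of loops does not depend on $N$ or on the type, and each loop has length at least $N/M_0$.
\item Each basis vector lies in a single site. The site of any base vector and the site of any remote vector are at distance greater than $10r$.
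\end{enumerate}
\end{lemma}

\begin{proof}
The module $\Gamma(\pi_N)$ is the permutation module of $\Gamma\times\ZZ/N\ZZ$. If $k$ is the length of the cycles of $\Gamma$, then $w^k(\omega,i)=(\omega,i+\nu(c))$ for $\omega\in c$. Let $M_0:=\max_c|\nu(c)|$. The element $w$ has finite order on each $\Theta(\zeta_i)$. Let $N_0$ be a multiple of the product of these four orders and of all the $|\nu(c)|$.

Above the cycle $c$ there are $|\nu(c)|$ orbits of $\langle w\rangle$, each of length $L=kN/|\nu(c)|$. Each contains a point $\omega'$ whose second coordinate lies in $[0,M_0]$. For each such $\omega'$ and each vector $u$ in a basis of $\Theta(\zeta_i)$, set $v_j:=w^j(u\otimes\omega')$. Since $w^L$ is trivial on $\Theta(\zeta_i)$, we have $v_{j+L}=v_j$. Together these vectors form a basis of the tube, which gives (i).

The vector $v_j$ lies in the site with index $j\nu(c)/k+O(1)$ modulo $N$, and $L|\nu(c)|/k=N$. So every base vector is at distance $O(1)$ from the site $0$, while every remote vector is at distance at least $K/k-O(1)$ from it. The implied constants depend only on $w$. Hence (ii) holds if $K$ is large enough. Finally, we replace $N_0$ by a multiple to ensure that all loops have length at least $4K$.
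\end{proof}

We fix $K$, $N_0$, and $M_0$. Since the basis in Lemma \ref{loops} respects the sites, each dual basis vector $v_i^*$ vanishes on all sites other than that of $v_i$.

\section{Chains of cyclic operators}\label{sec:chains}

This section is pure linear algebra. A \emph{block} is a vector space with an invertible regular operator. A \emph{chain} is a sequence $(V_1,A_1),\ldots,(V_k,A_k)$, each member of which is designated as a loop or as a block, together with an index $1\leq\mu<k$. The members $V_1,\ldots,V_\mu$ are called \emph{left}, and the others \emph{right}. We require that
\begin{enumerate}[\rm(a)]
\item $V_1$, $V_\mu$, and all right members are loops, and no two blocks are adjacent;
\item the length of each right loop exceeds the dimension of each block by at least $4K$.
\end{enumerate}
Let $f_l(t):=\det(t-A_l)$, so that $f_l(0)\neq0$. In a loop $V_l$ of length $L$, expanding the resolvent gives, for $K\leq\alpha\leq L-K$,
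\begin{equation}\label{transfer}
v_0^*(t-A_l)^{-1}v_{\alpha+1}=v_{L-1-\alpha}^*(t-A_l)^{-1}v_0=\frac{t^\alpha}{t^L-1}=\frac{t^\alpha}{f_l}.
\end{equation}
The vectors $v_{\alpha+1}$ and $v_{L-1-\alpha}$ are remote.

We now choose $u_l\in V_l$ and $\phi_l\in V_l^*$. For a left loop, take $u_l=v_{K+1}$ and $\phi_l=v_0^*$. For a right loop, take $u_l=v_0$ and $\phi_l=v_{L-1-K}^*$. For a block, identify $(V_l,A_l)$ with multiplication by $t$ on $\FF[t]/(f_l)$, take $u_l=1$, and let $\phi_l$ be the coefficient of $t^{\deg f_l-1}$. In all cases
\begin{equation}\label{transfer2}
\phi_l(t-A_l)^{-1}u_l=t^{\eta_l}/f_l,\qquad 0\leq\eta_l\leq\deg f_l.
\end{equation}
On $V_1\oplus\cdots\oplus V_k$, define
$$A:=A_1\oplus\cdots\oplus A_k,\qquad B:=A+\sum_{l=1}^{k-1}u_{l+1}\otimes\phi_l.$$
A \emph{return map} is a linear combination of maps $v\otimes v'^*$, where $v$ is a remote vector of a left loop and $v'$ is a remote vector of a right loop. Let $\PC_n$ be the span of the monomials $t^i$ with $2K\leq i\leq n-2K$.

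\begin{propo}\label{chain}
Consider a chain of total dimension $n$. Let $g\in\GL_n(\FF)$ be regular, and suppose that
$$\det(t-g)-\det(t-A)\in\PC_n.$$
Then there is a return map $Z$ such that $B+Z$ is similar to $g$.
\end{propo}

\begin{proof}
(i) Let $V^-$ and $V^+$ be the sums of the left and the right members. Put $u:=u_{\mu+1}$ and $\phi:=\phi_\mu$. For any return map $Z$, we can write
$$B+Z=\begin{pmatrix}B^-&Z\\u\otimes\phi&B^+\end{pmatrix}$$
on $V^-\oplus V^+$. We first show that this operator is regular.

The operator $B^-$ is block bidiagonal. So, by \eqref{transfer2}, $\phi(t-B^-)^{-1}u_1$ is a power of $t$ divided by $f_1\cdots f_\mu$. This fraction is in lowest terms, and its denominator has degree $n^-:=\dim V^-$. If $\phi\circ p(B^-)=0$ for a polynomial $p$, then $p(t)\phi(t-B^-)^{-1}u_1$ is a polynomial, so $p=0$ or $\deg p\geq n^-$. Hence $\phi(B^-)^{n^--1},\ldots,\phi B^-,\phi$ is a basis of $(V^-)^*$. In the same way, $u$ is a cyclic vector for $B^+$.

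Take the basis of $V^-$ dual to the one just described, followed by the basis $u,B^+u,\ldots$ of $V^+$. The matrix of $B+Z$ has all subdiagonal entries equal to $1$, and all entries below the subdiagonal equal to $0$. So its eigenspaces have dimension $1$. It remains to choose $Z$ so that $\det(t-B-Z)=\det(t-g)$.

\smallskip
(ii) As $u\otimes\phi$ has rank one, taking a Schur complement gives
$$\det(t-B-Z)=f_1\cdots f_k\cdot\bigl(1-\phi(t-B^-)^{-1}Z(t-B^+)^{-1}u\bigr).$$
Thus $\det(t-A)-\det(t-B-Z)$ is a linear function of $Z$. We must show that its image contains $\PC_n$.

Let $V_i$ be a left loop and $V_j$ a right loop, of lengths $L_i$ and $L_j$. Take $Z=v_{\alpha+1}\otimes v_{L_j-1-\beta}^*$, mapping $V_j$ to $V_i$, where $K\leq\alpha\leq L_i-K$ and $K\leq\beta\leq L_j-K$. By \eqref{transfer} and \eqref{transfer2}, the image contains
$$t^h\prod_{l<i}f_l\prod_{l>j}f_l,\qquad h=\alpha+\beta+\sum_{i<l<j}\eta_l.$$
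The exponent $h$ runs over an interval $I_{ij}$ of $L_i+L_j-4K+1$ consecutive integers. If $n_{ij}:=\sum_{l=i}^j\deg f_l$, then $I_{ij}\subseteq[2K,n_{ij}-2K]$.

\smallskip
(iii) Let $\SC_{ij}$ be the span of the polynomials
$$t^h\prod_{i\leq l<i'}f_l\prod_{j'<l\leq j}f_l,$$
where $V_{i'}$ and $V_{j'}$ are loops with $i\leq i'\leq\mu<j'\leq j$, and $h\in I_{i'j'}$. By (ii), the image contains $\SC_{1k}$. We prove that $\SC_{ij}\supseteq\PC_{n_{ij}}$ by induction on $j-i$. If $(i,j)=(\mu,\mu+1)$, then $I_{ij}=[2K,n_{ij}-2K]$, and the statement is clear.

For the induction step, we remove one end of the chain. If $j>\mu+1$, put $(i',j'):=(i,j-1)$ and $f:=f_j$. If $j=\mu+1$ and $i<\mu$, let $V_{i'}$ be the first loop after $V_i$, and put $j':=j$ and $f:=\prod_{i\leq l<i'}f_l$. In both cases
$$f\SC_{i'j'}\subseteq\SC_{ij},\qquad n_{i'j'}=n_{ij}-\deg f,\qquad\deg f\leq L_i+L_j-4K.$$
The inequality follows from $L_i\geq4K$ in the first case, and from (a) and (b) in the second.

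Since $f(0)\neq0$, any $\deg f$ consecutive powers of $t$ span $\FF[t]/(f)$. So any $p\in\PC_{n_{ij}}$ is congruent modulo $f$ to some $p_1$ in the span of the $t^h$ with $h\in I_{ij}$. Now $p_1\in\SC_{ij}\cap\PC_{n_{ij}}$, and $(p-p_1)/f\in\PC_{n_{i'j'}}$. By the induction hypothesis, $p-p_1\in f\SC_{i'j'}$, and hence $p\in\SC_{ij}$.
\end{proof}

\section{Word values with small eigenspaces}

We can now replace unwanted $w$-stable summands of $\Delta(C)$ by arbitrary regular matrices of larger size.

\begin{propo}\label{absorb}
There is a constant $M$ with the following property. Let $C$ be an invertible matrix over $\FF$, and let
$$\Delta(C)=X_0\oplus X_1\oplus\cdots\oplus X_k$$
be a decomposition into $w$-stable subspaces. For $1\leq i\leq k$, let $g_i\in\GL_{n_i}(\FF)$ be regular, with
$$n_i\geq M(\dim X_i+1),\qquad\det g_i=\det(w\mid X_i).$$
Then $(w|_{X_0})\oplus g_1\oplus\cdots\oplus g_k$ is a value of $w$ on the special linear group over $\FF$.
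\end{propo}

\begin{proof}
(i) For each $i\geq1$ we enlarge $X_i$ to a space $W_i$ of dimension $n_i$. Put $M_1:=4K|\Delta|+2DN_0$ and $d_i:=\dim X_i+M_1$. Write
$$n_i-\dim X_i-4K|\Delta|-2DN_0d_i=2DN+h,\qquad N_0\mid N,\quad0\leq h<2DN_0.$$
If $M$ is large enough, then $N\geq M_0(4K+d_i)$. By Lemma \ref{jets}, there is $C_i\in\SL_{4K}(\FF)$ such that
$$Y_i:=X_i\oplus\Delta(C_i)\oplus\FF^h$$
satisfies, for both signs,
\begin{equation}\label{match}
\det(1-sw^{\pm1}\mid Y_i)\equiv\det(1-sg_i^{\pm1})\pmod{s^{2K}}.
\end{equation}
Note that $\dim Y_i\leq d_i$. Let $W_i$ be the direct sum of $Y_i$, of $d_i$ tubes of length $N_0$ of each of the types $1$ and $2$, and of one tube of length $N$ of each of the types $3$ and $4$. Then $\dim W_i=n_i$.

A loop of length $L\geq4K$ contributes the factor $1-s^L$ to $\det(1-sw^{\pm1})$. So \eqref{match} also holds with $W_i$ in place of $Y_i$. The summands added to $X_i$ are modules on which the generators have determinant $1$, so $\det(w\mid W_i)=\det g_i$. For any $g\in\GL_n(\FF)$ we have
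$$\det(t-g)=t^n\det(1-t^{-1}g)=(-1)^n\det(g)\det(1-tg^{-1}).$$
It follows that
\begin{equation}\label{difference}
\det(t-g_i)-\det(t-w\mid W_i)\in\PC_{n_i}.
\end{equation}

\smallskip
(ii) Next we arrange $W_i$ as a chain. Decompose $Y_i$ into at most $d_i$ blocks under $w$, and decompose the tubes into loops by Lemma \ref{loops}. There are equally many loops of types $1$ and $2$, and at least $d_i$ of each. There are also equally many loops of types $3$ and $4$.

On the left, place the loops of types $2$ and $1$ alternately, beginning with type $2$ and ending with type $1$. Insert each block between a loop of type $2$ and the following loop of type $1$, using a different place for each block. On the right, place the loops of types $3$ and $4$ alternately. The right loops have length at least $N/M_0\geq4K+d_i$, so we have a chain, with $A=w|_{W_i}$.

By \eqref{difference} and Proposition \ref{chain}, there is $Z_i\in\End(W_i)$ such that $w|_{W_i}+Z_i$ is similar to $g_i$. Here $Z_i$ is the sum of the links $u_{l+1}\otimes\phi_l$ and a return map.

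\smallskip
(iii) The space $V:=X_0\oplus W_1\oplus\cdots\oplus W_k$ is a standard module. Its core is $J=X_0\oplus Y_1\oplus\cdots\oplus Y_k$, which is the sum of $\Delta(C\oplus C_1\oplus\cdots\oplus C_k)$ and a trivial module. Let $\sS$ consist of the sites of the base vectors in tubes of types $1$ and $2$, and of the remote vectors in tubes of types $3$ and $4$. Let $\sT$ consist of the sites of the remote vectors in tubes of types $1$ and $2$, and of the base vectors in tubes of types $3$ and $4$. By Lemma \ref{loops}(ii), $\sS$ and $\sT$ are at distance greater than $10r$.

Each link between two loops, and each term of a return map, goes from a site in $\sS$ to a site in $\sT$ of a different type. Each link into a block starts at a site of type $2$ in $\sS$. Each link out of a block ends at a site of type $1$ in $\sT$. Hence Proposition \ref{perturb} applies to $Z:=0\oplus Z_1\oplus\cdots\oplus Z_k$. So $w+Z\in w(\SL(V))$, and $w+Z$ is similar to $(w|_{X_0})\oplus g_1\oplus\cdots\oplus g_k$.
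\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
By Lemma \ref{delta}(i), for every invertible matrix $C$ there is a $w$-stable decomposition
$$\Delta(C)=U(C)\oplus R(C),$$
where $w$ acts on $U(C)$ as $C$, and $\dim R(C)=(|\Delta|-1)\dim U(C)$. Set
$$M':=M(|\Delta|+1),\qquad\varep:=\frac1{M'(1+M|\Delta|)}.$$
Let $g\in\SL_n(\FF)$ satisfy $e(g)\leq\varep n$. Its rational canonical form consists of $e(g)$ regular matrices. Let $g_1,\ldots,g_k$ be those whose sizes $n_1,\ldots,n_k$ are at least $M'$, and let $h_1,\ldots,h_{k'}$ be the others. Since $n>M'e(g)$, we have $k\geq1$.

Put $m_i:=\lfloor(n_i-M')/(MM'|\Delta|)\rfloor$. Then
$$\sum_{i=1}^km_i\geq\frac{n-M'e(g)}{MM'|\Delta|}-k\geq e(g)-k=k'.$$
So we can assign each of the spaces $R(h_j)$ to an index $i$, with at most $m_i$ of them assigned to $i$.

For $\lambda_1,\ldots,\lambda_{k-1}\in\FF^\times$, consider
$$C:=h_1\oplus\cdots\oplus h_{k'}\oplus\lambda_1\oplus\cdots\oplus\lambda_{k-1}.$$
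Let $X_0:=\bigoplus_jU(h_j)$. For $1\leq i\leq k$, let $X_i$ be the sum of the spaces $R(h_j)$ assigned to $i$, of $U(\lambda_i)$ if $i<k$, and of $R(\lambda_{i-1})$ if $i>1$. Then $\Delta(C)=X_0\oplus\cdots\oplus X_k$, and
$$M(\dim X_i+1)\leq M(|\Delta|+1+m_iM'|\Delta|)\leq n_i.$$

Choose $\lambda_1,\ldots,\lambda_{k-1}$ successively so that $\det(w\mid X_i)=\det g_i$ for $1\leq i<k$. The same equality then holds for $i=k$, because $\det(w\mid\Delta(C))=1=\det g$ and $w|_{X_0}=\bigoplus_jh_j$. By Proposition \ref{absorb}, $g\in w(\SL_n(\FF))$.
\end{proof}

\section{Finite groups and fibers of word maps}

In this section $\varep$ is the constant of Theorem \ref{main1}.

\begin{proof}[Proof of Theorem \ref{main2}]
Let $g\in\SL_n(q)$, and put $k:=e(g)$. Some irreducible polynomial occurs in exactly $k$ elementary divisors of $g$. The standard formula for the order of the centralizer of the corresponding primary component gives
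$$|\CB_{\GL_n(q)}(g)|\geq q^{k^2}(1-1/q)^k\geq q^{k^2-k}.$$
So the image of $g$ in $G$ has a centralizer of order at least $q^{k^2-k-2}$. If this image is not in $w(G)$, then $k>\varep n$ by Theorem \ref{main1}. For $n$ large, it follows that every element of $G\smallsetminus w(G)$ has a centralizer of order greater than $|G|^{\varep^2/2}$. This proves (i) with $\delta:=\varep^2/4$.

The group $\GL_n(q)$ has at most $q^n$ conjugacy classes \cite[Proposition 3.5]{FG}, so $G$ has at most $q^{n+1}$. Therefore
$$|G\smallsetminus w(G)|\leq q^{n+1}|G|^{1-\varep^2/2}\leq|G|^{1-\delta}$$
for $n$ large, which is (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
(i) Let $n\geq\max(2,1/\varep)$, and let $\mathbb K$ be the function field of $\SL_n$ over the given field. The generic point is a regular element of $\SL_n(\mathbb K)$. By Theorem \ref{main1}, the generic fiber $X$ of $w$ has a $\mathbb K$-point. This is the same as a rational section.

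The scheme $X$ is integral and regular, being a localization of $\SL_n^m$. So it is smooth over $\mathbb K$ at its rational point. Its smooth locus is therefore dense, is connected, and has a rational point, and hence is geometrically integral. It follows that the function field of $X$ is a regular extension of $\mathbb K$, so $X$ is geometrically integral.

\smallskip
(ii) The deduction from (i) is the Lang--Weil argument used in \cite{LST2}. Consider the word map over $\ZZ$. The set of points of $\SL_n$ over which the fiber is geometrically irreducible of dimension $(m-1)(n^2-1)$ is constructible \cite[\S\S9.5, 9.7]{EGA}. By (i), it contains the generic point of $\SL_n$ in every characteristic. So in each characteristic its complement lies in a proper hypersurface section of $\SL_n$. The degree of this section is bounded independently of the characteristic, as we see by spreading out from characteristic $0$ and treating the finitely many remaining primes separately.

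Both $\SL_n(q)$ and $\SU_n(q)$ are groups of rational points of $\FF_q$-forms of $\SL_n$, defined by boundedly many equations of bounded degree. Hence all but $O(|G|/q)$ elements $g\in G$ have a geometrically irreducible fiber of dimension $(m-1)(n^2-1)$. This fiber is defined over $\FF_q$ by equations of bounded degree. By \cite{LW},
$$|w^{-1}(g)|=(1+O(q^{-1/2}))|G|^{m-1}$$
for these $g$. They account for all but a proportion $O(q^{-1/2})$ of $G^m$, and the statement follows.
\end{proof}

We conclude with Waring's problem. For Chevalley groups over an infinite field and arbitrary non-trivial words, Hui, Larsen, and Shalev \cite{HLS} proved that every non-central element is a product of four word values. This was lowered to three for most types, including type $A$, in \cite{EG}. For non-powers in large rank, two values suffice, and central elements need not be excluded.

\begin{corol}\label{waring}
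Let $w_1$ and $w_2$ be non-powers. There exists $n_0$ such that
$$w_1(\SL_n(\FF))\,w_2(\SL_n(\FF))=\SL_n(\FF)$$
for every $n\geq n_0$ and every field $\FF$.
\end{corol}

\begin{proof}
Let $g\in\SL_n(\FF)$, with $n$ large. If $\FF$ is finite, then each $w_i$ takes more than half of the elements of $\SL_n(\FF)$ as values, by Theorem \ref{main2}(ii), and the statement follows. If $\FF$ is infinite, then $\SL_n(\FF)$ is Zariski dense in $\SL_n$, and the regular elements form a dense open subset. So there is $h\in\SL_n(\FF)$ such that both $h$ and $h^{-1}g$ are regular. By Theorem \ref{main1}, $h$ is a value of $w_1$ and $h^{-1}g$ is a value of $w_2$.
\end{proof}

\end{document}
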